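\documentclass[a4paper,11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,a4wide}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\R{\mathbb{R}}
\def\S{\mathbb{S}}
\def\E{\mathbb{E}}
\def\H{{\rm H}}
\def\B{{\rm B}}
\def\e{{\rm e}}
\def\tr{{\rm tr}\,}
\def\cof{{\rm cof}\,}
\def\Vol{{\rm Vol}\,}
\def\diam{{\rm diam}\,}

\begin{document}
\title[]{Optimal length bounds for Hausdorff limits of Euclidean submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the least amount of $\int|\H|^{m-1}$ that closed Euclidean $m$-submanifolds must spend to add a set of unit length to their Hausdorff limit. We do so for hypersurfaces of every dimension and, when $m\leqslant4$, in every codimension. A conjecture of Aubry and Grosjean, that thin cylinders are optimal, turns out to hold if and only if $m\leqslant 4$. The same constant is optimal in the bound of the extrinsic diameter by $\int|\H|^{m-1}$; for $m=2$ this proves Topping's diameter conjecture in arbitrary codimension.
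\end{abstract}

\maketitle

\section{Introduction}

Unless otherwise stated, submanifolds are smooth, closed, connected, immersed in $\R^{n+1}$ and of dimension $m$, with $2\leqslant m\leqslant n$. We write $E_\delta$ for the closed $\delta$-neighbourhood of a set $E$, $d_H$ for the Hausdorff distance and $m_1$ for the $1$-dimensional Hausdorff measure. Following E.~Aubry and J.-F.~Grosjean \cite{AG}, a sequence $(M_k)$ is said to converge weakly to a closed set $Z$ when $d_H(A_k,Z)\to0$ for some subsets $A_k\subset M_k$ with $\Vol A_k/\Vol M_k\to1$.

The Hausdorff limit of such a sequence can be larger than $Z$. The main theorem of \cite{AG} bounds the length of the excess by an integral of the mean curvature, up to a dimensional factor. The purpose of this paper is to find the best factor.

\subsection{Length of the Hausdorff limit}

Let $\B$ be the second fundamental form and $\H=\frac1m\tr\B$ the mean curvature vector. On a cylinder $\R\times r\S^{m-1}$, the integral of $|\H|^{m-1}$ per unit length is
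$$\gamma_m=\Bigl(\frac{m-1}{m}\Bigr)^{m-1}\Vol\S^{m-1}.$$
We call \emph{spindle} a concave $C^{1,1}$ function $r$ on an interval $[0,L]$, positive inside and zero at both ends. On the hypersurface of revolution of $\R^{m+1}$ with profile $r$, we have $\int|\H|^{m-1}=\gamma_mL\,\mathcal E(r)$, where
\begin{equation}\label{energy}
\mathcal E(r)=\frac1L\int_0^L\Bigl(1-\frac{rr''}{(m-1)(1+r'^2)}\Bigr)^{m-1}(1+r'^2)^{1-\frac m2}\,dt .
\end{equation}
We set $\kappa_m=\inf\mathcal E$, the infimum being over all spindles. It is computed in Theorem \ref{value} below. Here is our main result.

\begin{theorem}\label{Main}
Let $(M_k)$ converge weakly to $Z$, with $\int_{M_k}|\H|^{m-1}\leqslant A$. Up to a subsequence, $M_k$ converges in Hausdorff distance to a compact, connected set $Z\cup T$, with $T\cap Z=\emptyset$, and the images in $\R^{n+1}$ of the measures $|\H|^{m-1}dv$ converge weakly to a measure $\mu$.

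If $m\leqslant4$ or $n=m$, then any such limit satisfies
\begin{equation}\label{measure}
\mu(E)\geqslant\kappa_m\gamma_m\,m_1(E)\quad\text{for every Borel set }E\subset T.
\end{equation}
In particular $m_1(T)\leqslant A/(\kappa_m\gamma_m)$.

If $n>m\geqslant5$, the same holds with $\kappa_m$ replaced by an explicit constant $\kappa'_m>0$, independent of $n$, such that $\kappa_m'/\kappa_m\to1$ as $m\to\infty$.
\end{theorem}

The constant $\kappa_m\gamma_m$ cannot be increased, whatever the shape of $T$.

\begin{theorem}\label{constr}
Let $2\leqslant m\leqslant n$, let $Z$ be an $m$-submanifold and $T\subset\R^{n+1}\setminus Z$ a set of finite length such that $Z\cup T$ is compact and connected. There are $m$-submanifolds $M_k$ which converge weakly to $Z$, converge to $Z\cup T$ in Hausdorff distance, and satisfy
$$\limsup_k\int_{M_k}|\H|^{m-1}\leqslant\int_Z|\H|^{m-1}+\kappa_m\gamma_m\,m_1(T).$$
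\end{theorem}

The value of $\kappa_m$ is read on a first order equation. For $m\geqslant5$, define $\Theta$ on $(-\infty,1]$ by
$$\Theta\bigl(\lambda^{m-2}(m-1-(m-2)\lambda)\bigr)=\lambda^{m-2},\qquad\lambda\geqslant1 .$$
For $c\in(0,1)$, follow the solution of
\begin{equation}\label{ode}
g'=(1+s^2)^{-\frac m2}\,\Theta(\zeta),\qquad \zeta=(1+s^2)^{\frac m2-1}(c-sg),\qquad g(0)=0,
\end{equation}
for $s\geqslant0$, as long as $0<\zeta<1$. In that range $\Theta$ is smooth and $1\leqslant\Theta\leqslant\e$, so $g$ is increasing and Lipschitz. Hence $\zeta$ reaches $0$ or $1$ at a finite time $s_c$. We say that $c$ is \emph{subcritical} if $\zeta(s_c)=0$.

\begin{theorem}\label{value}
We have $\kappa_2=\kappa_3=\kappa_4=1$. For $m\geqslant5$, we have $0<\kappa_m<1$, and $\kappa_m$ is the supremum of the subcritical values. Moreover $\kappa_m\sim\e\sqrt{\pi\ln m}/m$ as $m\to\infty$.
\end{theorem}

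The bound $m_1(T)\leqslant C(m)A$ is Theorem 1.1 of \cite{AG}. Theorem 1.2 of the same paper realizes $T$ by thin tubes, at the cost $\gamma_mm_1(T)$; it also controls the topology and the spectrum, which we do not. Aubry and Grosjean conjecture that the gap between these two results comes from the first one only, that is, that $C(m)=1/\gamma_m$ is allowed. Take for $Z$ a small sphere and for $T$ a segment in Theorem \ref{constr}. The three theorems then show that the conjecture is true in every codimension for $m\leqslant4$ and false in every codimension for $m\geqslant5$, and that the best constant for hypersurfaces is always $1/(\kappa_m\gamma_m)$.

When $n>m\geqslant5$, we determine the best constant only up to the factor $\kappa_m'/\kappa_m$. We do not know whether \eqref{measure} holds in that case.

\subsection{Application to the diameter}

Theorem \ref{Main} is deduced from a local form of the next inequality, in which $\diam$ is the extrinsic diameter.

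\begin{theorem}\label{diameter}
If $m\leqslant4$ or $n=m$, every $m$-submanifold $M$ of $\R^{n+1}$ satisfies
$$\int_M|\H|^{m-1}\,dv\geqslant\kappa_m\gamma_m\,\diam M,$$
and the constant is optimal. For $m=2,3,4$ the constant is $\pi$, $\frac{16\pi}9$, $\frac{27\pi^2}{32}$ respectively, and the inequality is strict. If $n>m\geqslant 5$, the inequality holds with $\kappa_m'$ in place of $\kappa_m$.
\end{theorem}

With a non-sharp constant, but for the intrinsic diameter, this is a theorem of P.~Topping \cite{Top2}. The constant $\pi$ for surfaces of $\R^3$ was conjectured in \cite{Top1}. It was recently obtained by Topping \cite{Top3} for embedded surfaces and then by T.~Miura \cite{Miu3} for immersed ones, so the case $m=n=2$ of Theorem \ref{diameter} is theirs. For earlier work under rotational symmetry, see \cite{Miu1} and the introduction of \cite{Top3}, which also credits Helmers and, in higher dimension, Li, Wan and Zhang.

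Miura's doubling theorem \cite[Theorem 1.1]{Miu2} states that if $\int|\H|\geqslant C\,\diam$ for all closed surfaces of $\R^{n+1}$, then $2\int_\Sigma|\H|+\frac\pi2{\rm Length}(\partial\Sigma)\geqslant C\,\diam\Sigma$ for all compact, connected surfaces $\Sigma$ with boundary immersed in $\R^{n+1}$. We therefore get the following bound, whose optimal constant was conjectured in \cite{Miu2} and established in $\R^3$ in \cite{Top3,Miu3}.

\begin{corollary}
Every compact, connected minimal surface $\Sigma$ immersed in a Euclidean space of any dimension satisfies ${\rm Length}(\partial\Sigma)\geqslant2\,\diam\Sigma$.
\end{corollary}

\subsection{Application to almost extremal hypersurfaces}

Let $m=n$. We write $\|f\|_2^2=\frac1{\Vol M}\int_M|f|^2$, $r_M$ for the radius of the smallest ball containing $M$, and $\lambda_1^M$ for the first nonzero eigenvalue. We say that $M$ is normalized if $\|\H\|_2=1$ and its center of mass is $0$. The inequalities of Hasanis--Koutroufiotis and Reilly then read $r_M\geqslant1$ and $\lambda_1^M\leqslant n$.

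\begin{theorem}\label{extremal}
Let $(M_k)$ be normalized hypersurfaces with $\limsup_k\int_{M_k}|\H|^{n-1}\leqslant A$, and with $r_{M_k}\to1$ or $\lambda_1^{M_k}\to n$. Every Hausdorff limit point is a compact, connected set $\S^n\cup T$, with $T\cap\S^n=\emptyset$ and
\begin{equation}\label{budget}
\Vol\S^n+\kappa_n\gamma_n\,m_1(T)\leqslant A.
\end{equation}
Conversely, if $n\geqslant4$, every compact, connected subset $\S^n\cup T$ of the closed unit ball that satisfies \eqref{budget} is the limit of such a sequence with $r_{M_k}\to1$.
\end{theorem}

For the extrinsic radius and $n\geqslant4$, the limit-set is thus known exactly; compare Theorems 1.5 and 1.6 of \cite{AG}.

The proofs in \cite{Top3,Miu3} rest on a Crofton formula applied to the mean-convex hull of a solid in $\R^3$. We use no hull. We add to the support function of $M$ a term which counts the extra components of the intersections of $M$ with half-spaces. This term is the total persistence in degree $0$ of the height function (see \cite{CEHM}). The key fact is that the Hessian of the resulting function has nonpositive singular part, and that its regular part is controlled by local maxima and by saddles with one ascending direction. At these points, G\aa rding's inequality \cite{Ga} gives a bound by the mean curvature alone. We then integrate over the normal bundle, in the manner of Chern and Lashof \cite{CL}, against a weight adapted to the direction of the diameter.

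Section \ref{height} contains the Hessian estimate. In Section \ref{local} we choose the weights and prove Theorems \ref{value} and \ref{diameter}. Section \ref{limit} is devoted to Theorem \ref{Main}, and Section \ref{examples} to Theorems \ref{constr} and \ref{extremal}. From now on $p=m-1$, $t_+=\max(t,0)$, and $C$ denotes constants whose value may vary.

\section{Some estimates on height functions}\label{height}

Let $X:M\to\R^{n+1}$ be an immersion and $f_\xi=\langle\xi,X\rangle$. A point $x$ is critical for $f_\xi$ when $\xi\in N_xM$, and the Hessian of $f_\xi$ at $x$ is then $-\B_\xi$, where $\B_\xi=-\langle\B,\xi\rangle$. The map
$$G:NM\to\R^{n+1},\qquad G(x,\xi)=\xi,$$
has Jacobian $|\det\B_\xi|$, and the image of its differential is $N_xM\oplus{\rm Im}\,\B_\xi$. Near a regular value of $G$, each critical point $x(\xi)$ depends smoothly on $\xi$. Differentiating $\langle\xi,dX\rangle=0$, we see that the critical value $f_\xi(x(\xi))$ has gradient $X(x(\xi))$ and Hessian $\B_\xi^{-1}$, extended by $0$ on $N_xM$.

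To obtain local estimates, we cut $M$ by balls and keep the balls. Let $K$ be the union of finitely many (possibly zero) disjoint closed balls $K_i$, of radii $r_i$, whose boundaries are transverse to $X$. Let $U$ be a union of components of $M\setminus X^{-1}(K)$, and $Y$ the compact space obtained by attaching $\overline U$ to $K$ along $X_{|\partial U}$. We call $Y$ a \emph{configuration} if it is nonempty and connected. The maps $X$ and $f_\xi$ extend naturally to $Y$. The basic example is $K=\emptyset$, $Y=M$.

By transversality, a whole neighbourhood in $M$ of any point of $\partial U$ maps continuously to $Y$, its part outside $U$ being sent to $K$ by $X$. So a point $z\in K$ has a neighbourhood in $Y$ which is a finite union of \emph{sheets}: a neighbourhood of $z$ in $K$, and the images of neighbourhoods in $M$ of the points of $\partial U\cap X^{-1}(z)$.

We say that $Y$ is \emph{algebraic} if $M$ is a nonsingular real algebraic subset of some $\R^d$ and $X$ is polynomial. Then $Y$ is a compact semialgebraic set. Indeed, if $K\neq\emptyset$ and $\rho={\rm dist}(X,K)$, it is the union of $K\times\{0\}$ and $\{(X(x),\rho(x),\rho(x)x):x\in U\}$. We refer to \cite{BCR} for the standard properties of semialgebraic sets (cell decomposition, curve selection, Hardt's triviality theorem).

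Let $W\geqslant 0$ be a quadratic form on $\R^{n+1}$, $W^T$ its restriction to $T_xM$, and $S$ a symmetric endomorphism of $T_xM$. If $S$ is invertible and has at most one negative eigenvalue, we set
$$\Lambda(W,S)=\langle W^T,\cof S\rangle_+,\qquad\text{where }\cof S=(\det S)S^{-1}.$$
Otherwise we set $\Lambda(W,S)=0$.

\begin{proposition}\label{hessian}
For any algebraic configuration $Y$, there is a Lipschitz, positively $1$-homogeneous function $\Phi$ on $\R^{n+1}$, of class $C^2$ outside a closed null set, such that:

1) $\Phi(\xi)\geqslant\max_Yf_\xi$;

2) the pointwise Hessian $\nabla^2\Phi$ is locally integrable, and the distributional Hessian of $\Phi$ is at most $\nabla^2\Phi\,d\xi$, in the sense of quadratic forms;

3) for almost every $\xi$ and every $W\geqslant0$,
\begin{equation}\label{pointwise}
\langle W,\nabla^2\Phi(\xi)\rangle\leqslant\sum_{x\in U,\ \xi\in N_xM}\frac{\Lambda(W,\B_\xi)}{|\det\B_\xi|}+\frac{\tr W}{|\xi|}\sum_ir_i .
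\end{equation}
\end{proposition}

\subsection{Two lemmas on trees}

Let $f$ be continuous on $Y$, and let $b(t)$ be the number of components of $\{f>t\}$. We set
$$\Phi(f)=\int_\R\bigl(b(t)-1_{\{t<0\}}\bigr)dt=\max f+\int_{-\infty}^{\max f}(b(t)-1)\,dt\ \in[\max f,+\infty].$$
For a finite nonempty set $E\subset Y$, we define $b_E(t)$ by counting only the components that meet $E$, and $\Phi_E(f)=\int_\R(b_E(t)-1_{\{t<0\}})dt$. Then $\Phi_E(f)\leqslant\Phi(f)$. Each component of $\{f>t\}$ contains a local maximum of $f$, so equality holds if $E$ contains all the local maxima.

Let $w_f(x,y)$ be the supremum of $\min_\Gamma f$ over the paths $\Gamma$ from $x$ to $y$. As $Y$ is locally path connected, $w_f(x,y)>t$ if and only if $x$ and $y$ lie in the same component of $\{f>t\}$.

\begin{lemma}\label{tree}
We have
$$\Phi_E(f)=\sum_{x\in E}f(x)-\max_{\mathcal T}\sum_{xy\in\mathcal T}w_f(x,y),$$
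where $\mathcal T$ runs over the abstract trees with vertex set $E$.
\end{lemma}

\begin{proof}
The edges of $\mathcal T$ with $w_f>t$ form a forest on $E\cap\{f>t\}$, each tree of which has all its vertices in one component of $\{f>t\}$. Hence
$$b_E(t)\leqslant\#\{x\in E:f(x)>t\}-\#\{xy\in\mathcal T:w_f(x,y)>t\}.$$
Equality holds for all $t$ if $\mathcal T$ is built by Kruskal's greedy rule: go through the values $t$ of $w_f$ on pairs of distinct points of $E$ in decreasing order, and add edges of weight $t$, without creating cycles, until all pairs with $w_f\geqslant t$ are linked. Integration in $t$ gives the formula.
\end{proof}

We set $\Phi(\xi)=\Phi(f_\xi)$. This function is positively $1$-homogeneous and satisfies 1). By Hardt's theorem, the number of components of $\{f_\xi>t\}$ takes finitely many values, each on a semialgebraic set of pairs $(\xi,t)$. By cell decomposition, $\Phi$ is semialgebraic, hence $C^2$ outside a closed null set.

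The sets of local maxima of the functions $f_\xi$ form a semialgebraic family, so they have at most $k_0$ components, with $k_0$ independent of $\xi$. On each component $f_\xi$ is constant, since it has only countably many locally maximal values. If $E$ consists of one point in each component, then $\Phi(\xi)=\Phi_E(f_\xi)$. Now $w_f$ is $1$-Lipschitz in $f$ for the uniform norm, so Lemma \ref{tree} gives
\begin{equation}\label{lip}
\Phi(\xi)\leqslant\Phi(f)+2k_0\|f-f_\xi\|_\infty\qquad\text{for every continuous }f.
\end{equation}
In particular $\Phi$ is Lipschitz on $\R^{n+1}$.

We say that $\xi$ is \emph{tame} if $\xi\neq0$ and $f_\xi$ has finitely many critical points on $M$. A local maximum of $f_\xi$ on $Y$ is then either a critical point in $U$ or the top of a ball $K_i$. So the local maxima are finite in number, and therefore strict.

\begin{lemma}\label{passes}
Let $\xi$ be tame, $f=f_\xi$, and $E$ the set of local maxima of $f$ on $Y$. There are a tree on $E$, with edges $x_jy_j$, and points $z_j\in Y$ such that
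\begin{equation}\label{exact}
\Phi(\xi)=\sum_{x\in E}f(x)-\sum_jf(z_j).
\end{equation}
The points $x_j,y_j$ lie in two distinct components $C_j,C'_j$ of $\{f>f(z_j)\}$, the pairs $\{C_j,C_j'\}$ are distinct, and there is a path $\Gamma_j\subset C_j\cup\{z_j\}\cup C_j'$ from $x_j$ to $y_j$.
\end{lemma}

\begin{proof}
Let $x\neq y$ in $E$ and $t=w_f(x,y)$. A decreasing intersection of compact connected sets is connected, so $x$ and $y$ lie in the same component of $\{f\geqslant t\}$. This set is the union of the closures of the finitely many components of $\{f>t\}$ and of some isolated points, the local maxima at level $t$. Hence $x,y\in\{f>t\}$, and their components are linked by a chain of components of $\{f>t\}$ in which consecutive closures meet.

At the level $t$ of the greedy rule, we may therefore use only edges between components $C_j,C_j'$ whose closures have a common point $z_j$. Such an edge has weight $f(z_j)=t$, whence \eqref{exact}. No pair is used twice, as this would create a cycle. The path $\Gamma_j$ is given by the curve selection lemma and the path connectedness of $C_j$ and $C_j'$.
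\end{proof}

\subsection{Proof of Proposition \ref{hessian}}
It remains to prove 2) and 3). We fix a unit vector $v\in\R^{n+1}$.

\medskip
\noindent\underline{There is no convex corner at a tame point}

Let $\xi$ be tame and $\varepsilon>0$. We use the notation of Lemma \ref{passes}. Choose a smooth function $u$ on $\R^{n+1}$ with $|u-\langle v,\cdot\rangle|\leqslant\varepsilon$, constant near each of the following finitely many points: the images of the critical points of $f_\xi$ on $M$, the tops and bottoms of the balls, and the points $X(z_j)$. Put $f^\tau=f_\xi+\tau\,u\circ X$.

For $|\tau|$ small, $f^\tau$ has the same critical points as $f_\xi$ on $M$ and on $\partial K$, and it has none inside $K$. Near these points $f^\tau-f_\xi$ is constant, so $E$ is also the set of local maxima of $f^\tau$. Moreover $\min_{\Gamma_j}f^\tau=f^\tau(z_j)$, because $z_j$ is the only minimum point of $f_\xi$ on $\Gamma_j$ and $u\circ X$ is constant near it. By Lemma \ref{tree},
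$$\Phi(f^\tau)\leqslant\sum_{x\in E}f^\tau(x)-\sum_jf^\tau(z_j).$$
The right-hand side is affine in $\tau$ and equals $\Phi(\xi)$ at $\tau=0$. With \eqref{lip} we get, for $|\tau|$ small depending on $\varepsilon$,
\begin{equation}\label{corner}
\Phi(\xi+\tau v)+\Phi(\xi-\tau v)-2\Phi(\xi)\leqslant4k_0\varepsilon|\tau|.
\end{equation}

\medskip
\noindent\underline{Proof of 2)}

By Sard's theorem, almost every line $\ell$ parallel to $v$ avoids $0$ and is transverse to $G$. We claim that all the points of such a line are tame. Otherwise, for some $\xi\in\ell$, the compact set $G^{-1}(\xi)$ has an accumulation point in the analytic curve $G^{-1}(\ell)$. It then contains a whole component of this curve, which must be a circle $\theta\mapsto(x(\theta),\xi)$. Along it, $\dot x\neq0$ and $\B_\xi\dot x=0$, so the image of $dG$ is orthogonal to $dX(\dot x)$. Transversality forces $\langle v,dX(\dot x)\rangle\neq0$. Thus $\langle v,X\rangle$ has no critical point on the circle, which is absurd.

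The restriction of $\Phi$ to $\ell$ is Lipschitz and semialgebraic. So there is a finite subset of $\ell$, of cardinality bounded independently of $\ell$, on each complementary interval of which $\Phi$ is $C^2$ with monotone derivative. The pointwise second derivative is then bounded in $L^1(\ell)$, uniformly in $\ell$. By \eqref{corner}, the jumps of the first derivative are nonpositive. By Fubini's theorem, $\nabla^2\Phi(v,v)$ is locally integrable and $\partial_v^2\Phi\leqslant\nabla^2\Phi(v,v)\,d\xi$ in the sense of distributions. Since $v$ is arbitrary, 2) follows.

\medskip
\noindent\underline{Proof of 3)}

Almost every $\xi$ has the following properties: it is a regular value of $G$, the function $\Phi$ is $C^2$ near $\xi$, no critical point of $f_\xi$ lies in $X^{-1}(\partial K)$, and no top of a ball lies in $X(M)$. The last two hold because $X^{-1}(\partial K)$ has dimension $m-1<n$. We fix such a $\xi$ and apply Lemma \ref{passes}.

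The set $E$ consists of the tops of the balls and of the critical points in $U$ with $\B_\xi>0$. For $\xi'$ near $\xi$, the local maxima of $f_{\xi'}$ are their continuations $x(\xi')$. We denote by $h_x(\xi')$ the corresponding values. At $\xi$, the Hessian of $h_x$ is $\B_\xi^{-1}$ if $x\in U$, and is at most $r_i|\xi|^{-1}{\rm Id}$ if $x$ is the top of $K_i$.

We now join $x_j(\xi')$ to $y_j(\xi')$ by a path on which the minimum $h_j(\xi')$ of $f_{\xi'}$ is a smooth function of $\xi'$, with $h_j(\xi)=f_\xi(z_j)$. Away from $z_j$, the path $\Gamma_j$ stays above the level $f_\xi(z_j)$ by a fixed amount, so small changes there do not affect the minimum. Only a neighbourhood of $z_j$ matters.

Suppose first that $z_j\in U$. The set $\{f_\xi>f_\xi(z_j)\}$ is locally disconnected at $z_j$. So $z_j$ is critical and, by the Morse lemma, $\B_\xi$ has exactly one negative eigenvalue there. There are exactly two local components, so $z_j$ determines $\{C_j,C_j'\}$ and occurs for only one index $j$. In a chart, we may assume that $\Gamma_j$ is near $z_j$ a segment along which $f_\xi$ has positive second derivative. We translate this segment so that it passes through the critical point $z_j(\xi')$. Then $h_j(\xi')$ is the critical value, and its Hessian at $\xi$ is $\B_\xi^{-1}$.

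Suppose now that $z_j\in K$. It is not the top of a ball, and $f_\xi$ is not critical at $z_j$ on any sheet coming from $M$. On each suitably chosen sheet through $z_j$, the set $\{f_\xi>f_\xi(z_j)\}$ is therefore connected, and it contains a smooth arc issued from $z_j$ along which $f_\xi$ has positive derivative, including at $z_j$. Each of $C_j$ and $C_j'$ contains one of these sets. So we may assume that $\Gamma_j$ is made of two such arcs near $z_j$. Then $h_j(\xi')=\langle\xi',X(z_j)\rangle$, which is linear.

By Lemma \ref{tree} we have $\Phi\leqslant\sum_{x\in E}h_x-\sum_jh_j$ near $\xi$, with equality at $\xi$ by \eqref{exact}. Hence
$$\nabla^2\Phi(\xi)\leqslant\sum_{x\in E\cap U}\B_\xi^{-1}(x)-\sum_{z_j\in U}\B_\xi^{-1}(z_j)+\frac{\sum_i r_i}{|\xi|}\,{\rm Id}.$$
We have $\det\B_\xi>0$ in the first sum and $\det\B_\xi<0$ in the second. So each term of these sums, with its sign, equals $\cof\B_\xi/|\det\B_\xi|$. This gives \eqref{pointwise}.\qed

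\subsection{An algebraic lemma}

We use the following theorem of G\aa rding \cite{Ga}. Let $q$ be a real homogeneous polynomial of degree $p$ such that $q(W)>0$ and $t\mapsto q(S+tW)$ has only real roots for every $S$. Then the set $\mathcal C$ of those $S$ for which all the roots are negative is an open convex cone, on which $q^{1/p}$ is positive and concave.

\begin{lemma}\label{algebra}
Let $\lambda>0$ and $0<a\leqslant p-(p-1)\lambda$, with $a=1$ if $p=1$. Let $e\in\R^m$ be a unit vector and $W=a\,e\otimes e+\frac1p({\rm Id}-e\otimes e)$. Every invertible symmetric $m\times m$ matrix $S$ with at most one negative eigenvalue satisfies
$$\langle W,\cof S\rangle\leqslant\lambda^{1-p}\Bigl(\frac{\tr S}p\Bigr)_+^p .$$
\end{lemma}

\begin{proof}
Put $q(S)=\langle W,\cof S\rangle$. If $p=1$ then $q(S)=\tr S$, so we assume $p\geqslant2$ and $q(S)>0$. We have $q(S+tW)=\frac d{dt}\det(S+tW)$, and the roots of $\det(S+tW)$ are the eigenvalues of $-W^{-1/2}SW^{-1/2}$. By Rolle's theorem, G\aa rding's theorem applies to $q$. For our matrix $S$, at most one of these eigenvalues is nonnegative. By interlacing, all the roots of $q(S+tW)$ except possibly the largest are negative. So is the largest, since $q(S)>0$. Thus $S\in\mathcal C$, and likewise ${\rm Id}\in\mathcal C$.

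Let $\overline S=y\,e\otimes e+x({\rm Id}-e\otimes e)$ be the average of the conjugates of $S$ by the isometries that fix $e$. These preserve $q$ and $\mathcal C$, so $\overline S\in\mathcal C$ and
$$q(S)\leqslant q(\overline S)=x^{p-1}(ax+y).$$
The polynomial $q(\overline S+t\,{\rm Id})$ is positive for $t\geqslant0$ and vanishes at $t=-x$, so $x>0$. With $h=\tr S/p=x+y/p$, Young's inequality gives
\[q(\overline S)\leqslant x^{p-1}\bigl(ph-(p-1)\lambda x\bigr)\leqslant\lambda^{1-p}h_+^p.\qedhere\]
\end{proof}

\section{Proof of Theorems \ref{value} and \ref{diameter}}\label{local}

For given $m$, $n$ and $c>0$, we consider the following property: there is $C=C(m,n,c)$ such that every configuration satisfies
\begin{equation}\tag{$D_c$}
c\,\gamma_m\,\diam X(Y)\leqslant\int_U|\H|^p\,dv+C\sum_ir_i .
\end{equation}

\begin{proposition}\label{Dc}
Property $(D_c)$ holds in each of the following cases:

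1) $m\leqslant4$ and $c=1$;

2) $m\geqslant5$ and $c=\kappa_m'$, defined by \eqref{kprime} below;

3) $n=m\geqslant5$ and $c$ is subcritical.
\end{proposition}

\subsection{Reduction to one variable}

By the Nash--Tognoli theorem \cite[Chapter 14]{BCR}, $M$ is diffeomorphic to a nonsingular real algebraic set, and $X$ is then a $C^2$ limit of polynomial immersions. By transversality, the preimages of the $K_i$ by these immersions differ from the $X^{-1}(K_i)$ by diffeomorphisms of $M$ tending to the identity. We get algebraic configurations for which all the terms of $(D_c)$ converge. So we may assume that $Y$ is algebraic.

Let $d=\diam X(Y)$. We choose coordinates $\R^{n+1}=\R e_0\oplus\R^n$ such that $\pm\frac d2e_0\in X(Y)$, and we write $\xi=(s,\eta)$. The function of Proposition \ref{hessian} then satisfies $\Phi(s,\eta)\geqslant d|s|/2$.

We call \emph{weight} a pair $(\alpha,\beta)$ of even, nonnegative, compactly supported functions on $\R$, with $\alpha$ Lipschitz and $\beta$ bounded and measurable, such that
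$$F=\alpha+sg\ \text{ is convex, where }\ g(s)=\int_0^s\beta .$$

\begin{lemma}\label{onedim}
Let $\phi\geqslant d|s|/2$ be a Lipschitz function on $\R$, and let $P,Q\in L^1_{loc}$ satisfy $\phi''\leqslant P$ and $\phi-s\phi'\leqslant Q$ in the sense of distributions. For any weight we have
$$\int_\R(\alpha P+\beta Q)\,ds\geqslant\int_\R\phi\,dF'\geqslant\alpha(0)\,d.$$
\end{lemma}

\begin{proof}
The left-hand side is at least $\int-\alpha'\phi'+\beta(\phi-s\phi')=\int(g-F')\phi'+g'\phi$. As $g-F'$ has compact support, this equals $\int\phi\,dF'$. The measure $dF'$ is even and nonnegative, and $\int_0^\infty s\,dF'=[sF'-F]_0^\infty=\alpha(0)$.
\end{proof}

\subsection{Arbitrary codimension}

Let $\varrho$ be the standard Gaussian density on $\R^n$. Let $\phi(s)$, $P(s)$ and $Q(s)$ be the integrals against $\varrho(\eta)d\eta$ of $\Phi$, of $\nabla^2\Phi(e_0,e_0)$ and of the trace of $\nabla^2\Phi$ on $\R^n$. By homogeneity, $P$ and $Q$ are locally integrable, and point 2) of Proposition \ref{hessian} can be tested against functions with Gaussian decay. Euler's identity gives
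$$\int\Phi\,\sum_i\partial_{\eta_i}^2\varrho\,d\eta=\int\langle\eta,\nabla_\eta\Phi\rangle\varrho\,d\eta=\phi-s\phi'.$$
So $\phi''\leqslant P$ and $\phi-s\phi'\leqslant Q$. We set $W=\varrho(\eta)\bigl(\alpha(s)\,e_0\otimes e_0+\beta(s)({\rm Id}-e_0\otimes e_0)\bigr)$. Lemma \ref{onedim}, Inequality \eqref{pointwise} and the area formula for $G$ give
\begin{equation}\label{gauss}
\alpha(0)\,d\leqslant\int_\R\phi\,dF'\leqslant\int_U\int_{N_xM}\Lambda(W,\B_\xi)\,d\xi\,dv+C\sum_ir_i .
\end{equation}

Fix $x\in U$, and let $\tau\in[0,1]$ be the squared norm of the normal part of $e_0$. For a suitable unit vector $e\in T_xM$,
$$W^T=p\beta\varrho\,\Bigl(a\,e\otimes e+\frac1p({\rm Id}-e\otimes e)\Bigr),\qquad a=\frac{(1-\tau)\alpha+\tau\beta}{p\beta}.$$
Here and below, $\alpha$ and $\beta$ are positive on the same open interval and vanish elsewhere. Let $\E$ be the expectation for the standard Gaussian measure on $N_xM$. This space has dimension $n-p$, so $\varrho(\eta)d\xi$ has density $(2\pi)^{-p/2}\e^{s^2/2}$ with respect to that measure. We have $\tr\B_\xi=m|\H|\,y$, where $y$ is a linear form of norm $1$ on $N_xM$. Finally, $(2\pi)^{-p/2}\,\E[y_+^p]=1/\Vol\S^p$. If $\lambda$ satisfies the assumptions of Lemma \ref{algebra}, we obtain
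\begin{equation}\label{J}
\int_{N_xM}\Lambda(W,\B_\xi)\,d\xi\leqslant\frac{|\H|^p}{\gamma_m}\,J,\qquad J=\frac{\E\bigl[y_+^p\,\lambda^{1-p}\,p\beta(s)\,\e^{s^2/2}\bigr]}{\E[y_+^p]} .
\end{equation}
Thus $(D_c)$ holds with $c=\alpha(0)$ as soon as $J\leqslant1$ at every point.

\medskip
\noindent\underline{The case $m\leqslant4$}

We take $\alpha=p\beta=(1-u)_+^3$, where $u=s^2/(3p)$. Then $\alpha(0)=1$ and
$$F''=\alpha''+2\beta+s\beta'=\frac8p\,u^2(1-u)_+\geqslant0 .$$
We have $a=1-\tau+\tau/p$, so we can take $\lambda=1+\tau/p$. If $p\leqslant2$, then $p\beta\leqslant\e^{-s^2/2}$ and $J\leqslant1$.

If $p=3$, we have for $|s|<3$
$$\ln\bigl(3\beta\,\e^{s^2/2}\bigr)\leqslant\frac{s^2}6-\frac{s^4}{54}\leqslant\frac{s^2}6-\frac{s^4}{72}\leqslant\ln\Bigl(1+\frac{s^2}6\Bigr).$$
The Gaussian variable $s=\langle\xi,e_0\rangle$ has variance $\tau$. So $s=\theta y+y'$, with $\theta^2\leqslant\tau$ and $y'$ independent of $y$, centered, of variance $\tau-\theta^2$. Since $\E[y_+^5]=4\,\E[y_+^3]$, we get $\E[y_+^3s^2]=(\tau+3\theta^2)\E[y_+^3]\leqslant4\tau\,\E[y_+^3]$. Hence
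$$J\leqslant\frac{1+2\tau/3}{(1+\tau/3)^2}\leqslant1 .$$
This proves point 1) of Proposition \ref{Dc}. When $Y=M$, we have in fact shown that
\begin{equation}\label{strict}
\int_M|\H|^p\,dv\geqslant\gamma_m\int_{\R^{n+1}}\bigl(\max_Mf_\xi\bigr)\,F''(s)\varrho(\eta)\,d\xi ,
\end{equation}
and this extends to all smooth immersions by approximation. As $X(M)$ is not contained in a line, for each $s$ we have $\max_Mf_\xi>d|s|/2$ on a nonempty open set of $\eta$. So the right-hand side of \eqref{strict} is strictly larger than $\gamma_md$.

\medskip
\noindent\underline{The case $m\geqslant5$}

Let $a_0=1/\ln p\in[1/p,1]$ and $\lambda=(p-a_0)/(p-1)$. We define $\sigma>0$ and $\kappa'_m$ by
\begin{equation}\label{kprime}
\sigma\,\e^{\sigma^2/2}\int_0^\sigma\e^{-s^2/2}ds=a_0p,\qquad\kappa_m'=\frac{\lambda^{p-1}}p\,\sigma\int_0^\sigma\e^{-s^2/2}ds .
\end{equation}
We take $\beta=\frac1p\lambda^{p-1}\e^{-s^2/2}1_{\{|s|<\sigma\}}$ and $\alpha=(\kappa_m'-sg)_+$. Since $\kappa_m'=\sigma g(\sigma)$, we have $F=g(\sigma)\max(\sigma,|s|)$, which is convex. For $|s|<\sigma$,
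$$\alpha\leqslant\kappa_m'=a_0\lambda^{p-1}\e^{-\sigma^2/2}\leqslant a_0p\beta\qquad\text{and}\qquad\beta\leqslant a_0p\beta.$$
Hence $a\leqslant a_0=p-(p-1)\lambda$, and $J\leqslant1$. This proves point 2). As $p\to\infty$, we have $\sigma^2\sim2\ln p$ and $\lambda^{p-1}\to\e$, so
\begin{equation}\label{asym}
\kappa'_m\sim\frac{\e\sqrt{\pi\ln p}}p .
\end{equation}

\subsection{Hypersurfaces}

Let $n=m\geqslant5$. We now restrict $\Phi$ to the cylinder $\R\times\S^p=\{|\eta|=1\}$. Let $\Pi$ be the orthogonal projection on $\{e_0,\eta\}^\perp$, and $\Delta={\rm div}\,\nabla$ the Laplacian of $\S^p$. For a smooth $1$-homogeneous function $\Psi$, we have on the cylinder
$$\langle\Pi,\nabla^2\Psi\rangle=\Delta\Psi+p\,(\Psi-s\,\partial_s\Psi).$$
By homogeneity, point 2) of Proposition \ref{hessian} thus gives
$$\partial_s^2\Phi\leqslant\nabla^2\Phi(e_0,e_0),\qquad\Delta\Phi+p\,(\Phi-s\,\partial_s\Phi)\leqslant\langle\Pi,\nabla^2\Phi\rangle$$
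in the sense of distributions on the cylinder. So Lemma \ref{onedim} applies to the means over $\S^p$ of $\Phi$, $\nabla^2\Phi(e_0,e_0)$ and $\frac1p\langle\Pi,\nabla^2\Phi\rangle$. By homogeneity again, \eqref{pointwise} holds almost everywhere on the cylinder.

Put $\omega=\sqrt{1+s^2}$ and $W=\alpha\,e_0\otimes e_0+\frac\beta p\,\Pi$. To a unit normal $\nu\neq\pm e_0$ at $x\in U$ corresponds the point $\xi=(s,\eta)=\omega\nu$ of the cylinder. The volume element of $\S^m$ is $\omega^{-p-2}ds\,d\eta$, so the map $(x,\nu)\mapsto\xi$ has Jacobian $\omega^{p+2}|\det\B_\nu|=\omega|\det\B_\xi|$. The area formula gives
\begin{equation}\label{sphere}
\alpha(0)\,d\,\Vol\S^p\leqslant\int_U\sum_{\nu}\omega\,\Lambda(W,\B_\xi)\,dv+C\sum_ir_i ,
\end{equation}
where the first sum is over the unit normals $\nu\neq\pm e_0$ at $x$.

For any $c\in(0,1)$, let $g$ be the solution of \eqref{ode}. By definition of $\Theta$, there is a smooth function $\lambda(s)\in(1,\frac p{p-1})$ on $[0,s_c)$ such that
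\begin{equation}\label{param}
g'=\omega^{-1-p}\lambda^{p-1},\qquad c-sg=\omega^{1-p}\lambda^{p-1}\bigl(p-(p-1)\lambda\bigr).
\end{equation}
Assume that $c$ is subcritical. We take $\alpha=c-sg$ and $\beta=g'$ on $[0,s_c)$, and extend them by zero and by evenness. Then $\alpha$ is Lipschitz and $F=g(s_c)\max(s_c,|s|)$, so $(\alpha,\beta)$ is a weight with $\alpha(0)=c$. With $e=(e_0-s\eta)/\omega$, we have for $|s|<s_c$
$$W^T=\frac\alpha{\omega^2}\,e\otimes e+\frac\beta p({\rm Id}-e\otimes e),\qquad\frac\alpha{\omega^2\beta}=p-(p-1)\lambda .$$
Lemma \ref{algebra} gives
$$\omega\,\Lambda(W,\B_\xi)\leqslant\omega\beta\lambda^{1-p}\Bigl(\frac{\omega\,\tr\B_\nu}p\Bigr)^p_+=\Bigl(\frac{\tr\B_\nu}p\Bigr)^p_+ .$$
The sum of the right-hand side over the two unit normals is $(m|\H|/p)^p$. So \eqref{sphere} gives $(D_c)$, and Proposition \ref{Dc} is proved.\qed

\subsection{Spindles and end of the proofs}

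\begin{lemma}\label{spindles}
1) For every $\varepsilon>0$, there is a closed smooth hypersurface $\Sigma\subset\R^{m+1}$ with $\int_\Sigma|\H|^p\leqslant(\kappa_m\gamma_m+\varepsilon)\,\diam\Sigma$.

2) We have $\kappa_m\leqslant1$, and $\kappa_m<1$ if $m\geqslant5$.

3) If $m\geqslant5$ and $c\in(0,1)$ is not subcritical, then $\kappa_m\leqslant c$.
\end{lemma}

\begin{proof}
1) Take an almost minimizing spindle $r$. By mollifying $r''$ and integrating twice, we may assume that $r$ is smooth on $[0,L]$. Its hypersurface of revolution has two conical tips at distance $L$. Rounding them off at a scale $\delta$ involves curvatures $O(\delta^{-1})$ on a volume $O(\delta^m)$. So it changes $\int|\H|^p$ and the diameter by $O(\delta)$.

2) For $r=\varepsilon\,t(1-t)$ on $[0,1]$, Formula \eqref{energy} gives
$$\mathcal E(r)=1-\int_0^1\Bigl(rr''+\frac{m-2}2\,r'^2\Bigr)dt+O(\varepsilon^4)=1-\frac{m-4}6\,\varepsilon^2+O(\varepsilon^4).$$

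3) Fix $s_0\in(0,s_c)$ and put $u(s)=p\,\omega^2(\lambda-1)$, which is positive on $[0,s_0]$. Starting from $(r,s)=(1,0)$ at $t=0$, we solve
$$\dot r=-s,\qquad r\dot s=u(s).$$
Since $d\ln r/ds=-s/u$ and $dt/ds=r/u$, the value $s=s_0$ is reached in finite time, with $r>0$. We then continue with the constant slope $-s_0$ until $r$ vanishes, at some time $L$.

On the curved part, the integrand of \eqref{energy} is $\omega^{1-p}\lambda^p$. By \eqref{param}, it equals
$$c-sg+ug'=c+\frac d{dt}\bigl(r\,g(s)\bigr).$$
On the straight part, it is $\omega(s_0)^{1-p}\leqslant c+\frac d{dt}(r\,g(s_0))+1-\zeta(s_0)$. Now $r\,g(s)$ vanishes at $t=0$ and at $t=L$. The even extension of $r$ is therefore, up to a translation, a spindle with $\mathcal E\leqslant c+1-\zeta(s_0)$. Finally $\zeta(s_0)\to1$ as $s_0\to s_c$.
\end{proof}

By point 1) of the lemma, $(D_c)$ implies $c\leqslant\kappa_m$, whatever $n\geqslant m$. For $m\leqslant4$, Proposition \ref{Dc} and point 2) then give $\kappa_m=1$. For $m\geqslant5$, we get $0<\kappa_m'\leqslant\kappa_m<1$, and every subcritical value is at most $\kappa_m$. By point 3), every $c\in(0,\kappa_m)$ is subcritical. So $\kappa_m$ is the supremum of the subcritical values, and
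\begin{equation}\label{allc}
(D_c)\text{ holds for every }c\in(0,\kappa_m)\text{ when }m\leqslant4\text{ or }n=m .
\end{equation}
Theorem \ref{diameter} follows by taking $Y=M$. Its optimality is point 1) of the lemma, and the strict inequality comes from \eqref{strict}.

It remains to bound $\kappa_m$ from above for large $m$. Let $c$ be subcritical and $I=\int_0^\infty\omega^{-1-p}ds$, so that $I\sim\sqrt{\pi/(2p)}$ and $g\leqslant\e I$. Then
$$c\leqslant\e Is+\omega^{1-p}\qquad\text{for every }s>0.$$
Indeed, this follows from $\zeta\leqslant1$ if $s\leqslant s_c$, and from $c=s_cg(s_c)$ otherwise. Choosing $s^2=2\ln p/p$, we get $\kappa_m\leqslant(1+o(1))\,\e\sqrt{\pi\ln p}/p$. With \eqref{asym}, this completes the proof of Theorem \ref{value} and shows that $\kappa_m'/\kappa_m\to1$.\qed

\section{Proof of Theorem \ref{Main}}\label{limit}

Let $X_k$ be the immersion of $M_k$. By Theorem \ref{diameter} and weak convergence, the sets $X_k(M_k)$ stay in a fixed ball. Up to a subsequence, they converge to a compact, connected set $M_\infty=Z\cup T$, and the curvature measures converge to a measure $\mu$ of mass at most $A$. The Michael--Simon inequality \cite{MS},
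\begin{equation}\label{MS}
(\Vol M_k)^{\frac{m-1}m}\leqslant C\int_{M_k}|\H|\,dv,
\end{equation}
and H\"older's inequality give $(\Vol M_k)^{1/m}\leqslant CA$. So the volume of $M_k$ outside any $Z_\delta$ tends to $0$.

In view of \eqref{allc} and Proposition \ref{Dc}, it is enough to show that $(D_c)$ implies $\mu\geqslant c\gamma_m\,m_1$ on $T$.

\medskip
\noindent\underline{The set $T$ has finite length}

This is known from \cite{AG}; we recall the argument. By a lemma of Topping \cite{Top2}, in the form of \cite[Lemma 4.2]{AG}, there is $\delta_0(m)>0$ with the following property. If an intrinsic ball $B(y,r)$ has volume at most $\delta_0r^m$, then $\int_{B(y,\rho)}|\H|^p\geqslant\delta_0\rho$ for some $\rho\in(0,r]$.

Let $x\in T$ and $0<4r<{\rm dist}(x,Z)$. For $k$ large, $M_k$ contains a minimizing geodesic of length $r$ starting at a point whose image tends to $x$. The intrinsic balls of radius $r$ centered on it are mapped into the closed Euclidean ball $B_x(3r)$, so their volumes tend uniformly to $0$ and the lemma applies. Among the balls $B(y,\rho)$ so obtained, we select a finite disjoint family whose triples cover the geodesic. Their radii add up to at least $r/6$, whence $\mu(B_x(3r))\geqslant\delta_0r/6$. By Vitali's covering lemma, $m_1(T)\leqslant CA$.

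\medskip
\noindent\underline{Lower bound on a connected subset}

Let $\Gamma\subset T$ be compact and connected. We claim that
\begin{equation}\label{continuum}
\mu(\Gamma)\geqslant c\gamma_m\,\diam\Gamma .
\end{equation}
Recall Eilenberg's inequality: $\int_\R\#(T\cap u^{-1}(\delta))\,d\delta\leqslant m_1(T)$ for any $1$-Lipschitz function $u$. So, for almost every $\delta\in(0,{\rm dist}(\Gamma,Z))$, the set $M_\infty\cap\{{\rm dist}(\cdot,\Gamma)=\delta\}$ has a finite number $q$ of points. Let $K$ be the union of the closed balls of radius $\varepsilon$ centered at these points. We take $\varepsilon$ so small that they are disjoint and, by Sard's theorem, such that their boundaries are transverse to all the $X_k$.

For $k$ large, $X_k(M_k)\cap\{{\rm dist}(\cdot,\Gamma)=\delta\}\subset K$. Hence $U_k=X_k^{-1}(\Gamma_\delta\setminus K)$ is a union of components of $M_k\setminus X_k^{-1}(K)$. Each of them has nonempty boundary, because $M_k$ is connected and is not mapped into $\Gamma_\delta$. So the space obtained by attaching $\overline{U_k}$ to $K$ has at most $q$ components $Y_k^l$, and each of them is a configuration.

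Let $\varepsilon_k=d_H(X_k(M_k),M_\infty)$. For $k$ large, the $\varepsilon_k$-neighbourhoods of the sets $X_k(Y_k^l)$ cover $\Gamma$. We project them on a line containing a diameter of $\Gamma$, and apply $(D_c)$ to each $Y_k^l$. This gives
$$c\gamma_m(\diam\Gamma-2q\varepsilon_k)\leqslant c\gamma_m\sum_l\diam X_k(Y^l_k)\leqslant\int_{X_k^{-1}(\Gamma_\delta)}|\H|^p\,dv+Cq\varepsilon .$$
Letting $k\to\infty$ and then $\varepsilon\to0$, we get $c\gamma_m\,\diam\Gamma\leqslant\mu(\Gamma_\delta)$. Letting $\delta\to0$ gives \eqref{continuum}.

\medskip
\noindent\underline{End of the proof}

Let $\Gamma\subset T$ be a rectifiable simple arc. We subdivide a subarc $\Gamma'$ at points which are not atoms of $\mu$ and apply \eqref{continuum} to each piece. Refining the subdivision gives $\mu(\Gamma')\geqslant c\gamma_mm_1(\Gamma')$. This inequality extends to the relatively open subsets of $\Gamma$ and, by outer regularity, to its Borel subsets.

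For almost every $\delta>0$, the set $T\cap\{{\rm dist}(\cdot,Z)=\delta\}$ is finite. Since $M_\infty$ is compact and connected, this set meets every component of the compact set $T\cap\{{\rm dist}(\cdot,Z)\geqslant\delta\}$. So $T$ is a countable union of compact, connected sets of finite length. Each such set is the union of countably many rectifiable simple arcs and of an $m_1$-null set \cite[Theorem 3.14]{Fa}. Hence $\mu(E)\geqslant c\gamma_mm_1(E)$ for every Borel set $E\subset T$.\qed

\section{Proof of Theorems \ref{constr} and \ref{extremal}}\label{examples}

\subsection{Proof of Theorem \ref{constr}}
We follow the scheme of \cite[Section 5]{AG}, with chains of small spindles in place of tubes. Fix $\varepsilon>0$.

\medskip
\noindent\underline{Approximation of $T$ by a graph}

Let $q(\delta)$ be the number of points of $T$ at distance $\delta$ from $Z$. This function is integrable, so there is $\delta<\varepsilon$ with $\delta q(\delta)<\varepsilon$. As above, each component of $T\cap\{{\rm dist}(\cdot,Z)\geqslant\delta\}$ contains one of these $q(\delta)$ points. It is also arcwise connected \cite[Lemma 3.12]{Fa}.

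In each component we choose a finite $\varepsilon$-dense set that contains the points at distance $\delta$ from $Z$. We join its points one at a time by arcs of the component, stopping at the first contact with the part already built. We replace the edges of the resulting finite tree by fine inscribed polygons. Finally we join the $q(\delta)$ points to $Z$ by segments of length $\delta$.

We get a finite graph $\mathcal G$ with straight edges, of total length at most $m_1(T)+\varepsilon$. Each of its components has a vertex on $Z$, and $d_H(Z\cup\mathcal G,Z\cup T)\leqslant2\varepsilon$.

\medskip
\noindent\underline{Chains of spindles}

Let $\Sigma\subset\R^{m+1}\subset\R^{n+1}$ be given by Lemma \ref{spindles}. We subdivide $\mathcal G$ into edges of length at most $\ell<\varepsilon$. On each edge we place a similar copy of $\Sigma$ having that edge as a diameter. As $\int|\H|^p$ scales like a length, its total over the copies is at most $(\kappa_m\gamma_m+\varepsilon)(m_1(T)+\varepsilon)$. Their total volume is $O(\ell^{m-1})$, hence less than $\varepsilon$ for $\ell$ small.

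It remains to connect the copies to one another and to $Z$ at the vertices. Given two sheets through the same point, we make each of them flat on a disc of radius $\rho$ by a cut-off on the disc of radius $2\rho$; the curvature stays bounded as $\rho\to0$. We then replace the two flat discs by the image, under a homothety of ratio $\rho$, of a fixed immersed connected sum of two unit discs which agrees with them near their boundaries. This changes the volume by $O(\rho^m)$, the integral $\int|\H|^p$ by $O(\rho)$, and the image by $O(\rho)$ in Hausdorff distance. Several sheets through a vertex are treated in the same way.

For $\rho$ small, we obtain a closed, connected submanifold which coincides with $Z$ outside sets of volume at most $2\varepsilon$. Letting $\varepsilon\to0$ gives the required sequence.\qed

\subsection{Proof of Theorem \ref{extremal}}
By Theorem 1.3 and Corollary 1.4 of \cite{AG}, the sequence $M_k$ converges weakly to $\S^n$, we have $\||\H|-1\|_2\to0$, and the normalized volume measures converge to the uniform probability measure of $\S^n$. By Theorem \ref{Main}, Inequality \eqref{budget} will follow from $\mu(\S^n)\geqslant\Vol\S^n$.

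The volumes $\Vol M_k$ are bounded above as in Section \ref{limit}. Since $\int_{M_k}|\H|\leqslant\Vol M_k$, they are bounded away from $0$ by \eqref{MS}. We may assume that they converge to some $v>0$. By Allard's compactness theorem \cite{Al}, a limit of integral varifolds with bounded masses and bounded first variations is integral. The limit has here the constant density $v/\Vol\S^n$ on $\S^n$, so $v\geqslant\Vol\S^n$. The inequality $|\H|^{n-1}\geqslant1-(n-1)\bigl||\H|-1\bigr|$ then gives $\mu((\S^n)_\delta)\geqslant v$ for every $\delta>0$, and \eqref{budget} follows.

For the converse, we apply the construction above with $Z=\S^n$. Then $M_k$ is the union of a subset of $\S^n$ of almost full measure and of a set whose volume tends to $0$ and on which $\int|\H|^{n-1}$ is bounded. As $n-1>2$, H\"older's inequality shows that $\|\H\|_2\to1$. The centers of mass tend to $0$, and $r_{M_k}\to1$ by Hausdorff convergence. It is then enough to normalize $M_k$ by similarities that tend to the identity.\qed

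\end{document}
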